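\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{On iterated sum sets and Wilkie's conjecture for approximate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z\subset\RR^m$ be definable in the real exponential field, or by restricted Pfaffian functions. We show that the transcendental part of $Z$ contains at most
$$(K\log|P|)^{O(\log K)}$$
points of any finite set $P\subset\RR^m$ with $|P+P|\le K|P|$. This is a form of Wilkie's conjecture in which rational points are replaced by an arbitrary approximate group. The exponent has the right order when $K\le\log|P|$.

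It follows that transcendence alone forces sum-product growth. If $f$ is a Pfaffian function with transcendental derivative and $|A+A|\le K|A|$, then the $k$-fold sum set of $f(A)$ has size $|A|^{k-o(1)}$, provided that $\log K\le(\log|A|)^{1-\delta}$.

The main tool is a family of separating polynomials, which controls Hilbert functions in an unbounded number of variables.
\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A$ of real numbers and a positive integer $k$, write
$$kA:=\{a_1+\dots+a_k:a_i\in A\},\qquad A^{(k)}:=\{a_1\cdots a_k:a_i\in A\}.$$
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that one of these sets always has size $|A|^{k-o(1)}$. Over the reals this was disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. The analogous statement for $A^{(k)}$ and $(A+1)^{(k)}$ fails as well \cite{RSW}.

What survives is that a set with very few products has almost as many sums, and almost as many products of shifts, as possible. Chang \cite{Chang} proved this for sums of rationals. The version for shifts is due to Hanson, Roche-Newton and Zhelezov.

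\begin{Theorem}[\cite{HRZ}]\label{thm:HRZ}
If $A\subset\QQ$ is finite and $|AA|\le K|A|$, then $|(A+1)^{(k)}|\ge|A|^k/(8k^4)^{kK}$ for every $k\ge2$.
\end{Theorem}

After taking logarithms, both results say that if $A+A$ is small then $kf(A)$ is nearly as large as possible. The function is $f(x)=e^x$ in one case and $f(x)=\log(1+e^x)$ in the other. The dependence on $K$ was made polynomial, at the cost of a factor $|A|^\epsilon$, in \cite{BC} and \cite{HRZ2}. The Subspace Theorem, combined with the weak polynomial Freiman--Ruzsa theorem \cite{GGMT}, gives such bounds over $\mathbb C$; see Chang \cite{Chang2} and Mudgal \cite{Mudgal}. Harrison, Mudgal and Schmidt \cite{HMS} treat correspondences between algebraic groups.

All of these proofs use the arithmetic of the particular function, through prime factorisation or through theorems of Mordell--Lang type. For a general $f$ the standard tool is convexity, following Elekes, Nathanson and Ruzsa \cite{ENR}. It does not give the optimal number of summands. For instance, the higher convexity theorem of Hanson, Roche-Newton and Rudnev \cite{HRR} uses $2^k-1$ signed summands to reach $|A|^{k-o(1)}$.

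We show that the arithmetic can be replaced by transcendence. Our results concern \emph{tame} sets, which are defined in Section \ref{sec:background}. These include every set definable in $\RR_{\exp}$, every restricted sub-Pfaffian set, and the graph of every Pfaffian function on an interval. A \emph{tame function} is an analytic function on an open interval whose graph is tame. Fix $0<\epsilon\le1$ for the whole paper, and for $K\ge2$ and $n\ge3$ put
$$\Phi(K,n):=\min\left\{(K\log n)^{\log K},\ (\log n)^{(\log K)^{1+\epsilon}}\right\}.$$

\begin{Theorem}\label{thm:sums}
Let $f:I\to\RR$ be a tame function whose derivative is not algebraic, and let $k\ge2$. There is $C=C(f,k,\epsilon)$ such that every finite $A\subset I$ with $|A|\ge3$ and $|A+A|\le K|A|$ satisfies
$$|kf(A)|\ge\frac{|A|^k}{\Phi(K,|A|)^C}.$$
\end{Theorem}

Thus $|kf(A)|=|A|^{k-o(1)}$ whenever $\log K\le(\log|A|)^{1-\delta}$ for a fixed $\delta>0$. Besides $e^x$ and $\log(1+e^x)$, the theorem applies to $x^\alpha$ for every irrational $\alpha$, to $x\log x$, to $\log\log x$ and to the error function. Some hypothesis on $f$ is needed, as $f(x)=x^2$ and $A=\{1,\dots,n\}$ show. A stronger statement, for weighted energies, is given in Theorem \ref{thm:energy}.

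Theorem \ref{thm:sums} comes from a counting theorem, which is our main result. The \emph{transcendental part} $Z^{\tr}$ of a set $Z\subset\RR^m$ is what remains after removing all connected semialgebraic subsets of positive dimension. Pila and Wilkie \cite{PW}, extending the method of Bombieri and Pila \cite{BP}, proved that $Z^{\tr}$ has $H^{o(1)}$ rational points of height at most $H$ when $Z$ is definable in an o-minimal structure. Wilkie conjectured the bound $(\log H)^{O(1)}$ for $\RR_{\exp}$, and this was proved by Binyamini, Novikov and Zak \cite{BNZ}. It turns out that a polylogarithmic bound does not require the points to be rational, or even algebraic. It is enough that they have few sums.

\begin{Theorem}\label{thm:main}
Let $Z\subset\RR^m$ be tame. There is $C=C(Z,\epsilon)$ such that every finite $P\subset\RR^m$ with $|P|\ge3$ and $|P+P|\le K|P|$ satisfies
$$|Z^{\tr}\cap P|\le\Phi(K,|P|)^C.$$
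\end{Theorem}

Freiman-type theorems reduce this to the case of a progression. Write $[N]^r$ for $\ZZ^r\cap[-N,N]^r$. By a \emph{progression of rank $r$ and side $N$} we mean the image of $[N]^r$ under a real affine map. Our proof handles rational maps at no extra cost.

\begin{Theorem}\label{thm:prog}
Let $Z\subset\RR^m$ be tame. There is $C=C(Z)$ with the following property. Let $r,d\ge1$ and $N\ge3$, let $\pi_0,\dots,\pi_m$ be real polynomials of degree at most $d$ in $r$ variables, and let
\begin{equation}\label{eq:P}
P=\left\{\left(\frac{\pi_1(u)}{\pi_0(u)},\dots,\frac{\pi_m(u)}{\pi_0(u)}\right):u\in[N]^r,\ \pi_0(u)\ne0\right\}.
\end{equation}
Then $|Z^{\tr}\cap P|\le(2dr\log N)^{Cr}$.
\end{Theorem}

Taking $r=2m$ and $d=m$ recovers Wilkie's conjecture. When $r$ and $d$ are fixed, one can pull $Z$ back to $\RR^r$ and use the known counting theorems; compare Pila \cite{Pila}. The exponent obtained from \cite{BNZ} in this way is an unspecified function of $r$. The content of Theorem \ref{thm:prog} is that the exponent is linear in $r$.

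This is best possible. Let $Z$ be the graph of $e^x$, let $p_1,\dots,p_r$ be the first $r$ primes, let $H\ge r\ge2$, and put
\begin{equation}\label{eq:example}
P=\Big\{\sum_{i=1}^rn_i\log p_i:0\le n_i<H\Big\}\times\big\{1,\dots,(p_1\cdots p_r)^H\big\}.
\end{equation}
Then $P$ has doubling at most $K=2^{r+1}$, and $\log|P|\le H^{O(1)}$. Hence $|Z\cap P|=H^r\ge(\log|P|)^{c\log K}$. So Theorem \ref{thm:main} is sharp up to the value of $C$ when $K\le\log|P|$.

We also obtain growth with no doubling hypothesis.

\begin{Theorem}\label{thm:growth}
Let $f:I\to\RR$ be a tame function which is not algebraic. There is $c=c(f)>0$ such that, for all $k\ge2$ and all finite $A\subset I$ with $|A|\ge2$,
$$\max\{|kA|,|kf(A)|\}\ge|A|^{c\log k/\log\log(k|A|)}.$$
\end{Theorem}

\begin{Corollary}\label{cor:subset}
For such an $f$ there is $c>0$ with the following property. If $A\subset I$ has $n\ge4$ elements, then one of the sets
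$$\Big\{\sum_{a\in B}a:B\subset A\Big\},\qquad\Big\{\sum_{a\in B}f(a):B\subset A\Big\}$$
has at least $\exp(c(\log n)^2/\log\log n)$ elements.
\end{Corollary}

For $f=\log$ and sets of integers, this is Chang's solution \cite{Chang} of the Erd\H{o}s--Szemer\'edi problem on subset sums and subset products. In that case the bound is sharp up to $c$, by \cite{ES}.

We should say what is not achieved. For the two special functions $e^x$ and $\log(1+e^x)$, the arithmetic methods give a better dependence on $K$ than Theorem \ref{thm:sums}. Also, Theorem \ref{thm:growth} says nothing until $k$ exceeds a power of $\log|A|$, so it does not contain the results of \cite{BC,HRZ2} for bounded $k$.

\subsection{Outline of the proof}

Let $B$ be a subset of a progression of rank $r$, lying on a tame hypersurface. Lift $B$ to $\ZZ^r$, and let $h_E(B)$ be the dimension of the space of polynomials of degree at most $E$ restricted to the lift. We never apply o-minimality in $\RR^r$. The hypersurface is studied only in its own ambient space, which has bounded dimension.

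Suppose that $B$ does not concentrate on an algebraic hypersurface of degree $D$. We then find large subsets $B_1,\dots,B_q$ and polynomials $Q_1,\dots,Q_q$ of degree $D$, such that on $B_i$ the polynomial $Q_i$ exceeds all the others by a factor of about $2^J$. The point is that $J$ can be much larger than $D$. Multiplying by the $Q_i$ approximately glues together arbitrary polynomials given on the different sets $B_i$. Since the lifted points have integer coordinates, this yields the exact inequality $\sum_ih_E(B_i)\le2h_{E+D}(B)$.

We can therefore divide the Hilbert function by $q/2$ while keeping a proportion $D^{-O(1)}$ of the points. With $q$ and $D$ equal to suitable powers of $r\log N$, this can happen only $O(r)$ times. Hence a proportion $D^{-O(r)}$ of $B$ lies on an algebraic hypersurface. An induction on dimension, as in \cite{PW}, completes the proof.

Several ideas are borrowed. Lemma \ref{lem:subspace} is a variant of the approximate Yomdin--Gromov parametrisation of \cite{BNZ}. The normalisation in Lemma \ref{lem:forster} is due to Barthe \cite{Barthe} and Forster \cite{Forster}. Counting the small singular values of an integer matrix, as in Lemma \ref{lem:rank}, is the device behind L\"uck's approximation theorem \cite{Luck}.

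\subsection{Notation}

Logarithms are natural, and doubling parameters satisfy $K\ge2$. The Euclidean norm is $|\cdot|$ and the supremum norm is $\|\cdot\|_\infty$. A \emph{hypersurface of degree $D$} is the zero set of a non-zero real polynomial of degree at most $D$. A function is \emph{algebraic} if its graph lies in such a hypersurface.

\section{Background on sharp o-minimality}\label{sec:background}

We refer to \cite{vdD} for o-minimal structures and cells. Fix an o-minimal expansion of the real field which is sharply o-minimal, with sharp cell decomposition and sharp derivatives, in the sense of \cite{BNZ}. Its definable sets are filtered by classes $\Omega_{F,\Delta}$, which increase with the \emph{format} $F$ and the \emph{degree} $\Delta$. We always take $\Delta\ge2$.

All formats and ambient dimensions below are bounded, and implied constants may depend on these bounds. We say that a set has \emph{complexity} $\Delta$ if it lies in $\Omega_{F,\Delta}$ with $F$ bounded. The complexity of a function is that of its graph. We use only the following properties.

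\begin{enumerate}
\item[(S1)] A hypersurface of degree $D$ has complexity $(2D)^{O(1)}$, whatever its coefficients.
\item[(S2)] A set defined from sets of complexity $\Delta$ by a first-order formula of bounded length has complexity $\Delta^{O(1)}$.
\item[(S3)] Given $s$ subsets of $\RR^n$ of complexity $\Delta$, there is a cell decomposition compatible with all of them. It has $(s\Delta)^{O(1)}$ cells, each of complexity $(s\Delta)^{O(1)}$.
\item[(S4)] Let $g$ be a function of complexity $\Delta$ on an open set, and let $j\ge1$. The dense open subset on which $g$ is $C^j$, and the partial derivatives of order at most $j$ on that subset, have complexity $(j\Delta)^{O(1)}$.
\end{enumerate}

A set $Z$ is \emph{tame} if there are $F$ and $\Delta$ such that every finite subset of $Z$ lies in some $Z'\subset Z$ with $Z'\in\Omega_{F,\Delta}$.

The structure generated by the restricted Pfaffian functions satisfies (S1)--(S4), by \cite{BV,BNZ}. The format and degree of a restricted Pfaffian function do not depend on the compact box to which it is restricted. Hence the graph of a Pfaffian function on an open interval is tame. By Wilkie's theorem \cite{Wilkie}, a set definable in $\RR_{\exp}$ is a projection of the zero set of an exponential polynomial, so it is tame for the same reason. This is also how $\RR_{\exp}$ is treated in \cite{BNZ}.

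After a permutation of the coordinates, a cell $Y\subset\RR^m$ of dimension $\mu$ is the graph of a continuous map on an open cell of $\RR^\mu$. In particular,
\begin{equation}\label{eq:cellcount}
|Y\cap A^m|\le|A|^\mu\qquad\text{for every finite }A\subset\RR.
\end{equation}
We call $Y$ \emph{algebraic} if any $\mu+1$ of the coordinates satisfy a non-trivial polynomial relation on $Y$. Points and open cells are algebraic.

\begin{Lemma}\label{lem:algcell}
Let $Y$ be an algebraic cell of dimension $\mu\ge1$, written as the graph of $g:U\to\RR^{m-\mu}$. Then $g$ is semialgebraic on every open box $U'\subset U$. In particular, if $Y\subset Z$ then $Y\cap Z^{\tr}=\emptyset$.
\end{Lemma}

\begin{proof}
Each coordinate $g_i$ satisfies $Q(z,g_i(z))=0$ for some polynomial $Q\ne0$. Take a semialgebraic cell decomposition compatible with $\{Q=0\}$ and $U'\times\RR$. Over an open cell in $U'$, the set $\{Q=0\}$ is a finite union of disjoint graphs of continuous semialgebraic functions. By connectedness, $g_i$ agrees with one of them. These open cells are dense in $U'$, so by continuity the graph of $g_i$ over $U'$ is the relative closure of a semialgebraic set. The last assertion follows because the boxes $U'$ cover $U$.
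\end{proof}

\section{Approximation by subspaces}

The next lemma says that a bounded definable map stays exponentially close to a few subspaces of small dimension. It is important that the number $s$ of coordinates is allowed to be large.

\begin{Lemma}\label{lem:subspace}
Let $X$ have complexity $\Delta$ and dimension at most $\mu$. Let $G=(g_1,\dots,g_s):X\to[-1,1]^s$, where each $g_i$ has complexity $\Delta$, and let $J\ge1$ be an integer. Then $X$ can be partitioned into $(s\Delta J)^{O(1)}$ classes with the following property. For each class there is a linear subspace $U\subset\RR^s$, with $\dim U\le J^\mu$, such that on this class $G$ is within $O(2^{-J})$ of $U$ in the norm $\|\cdot\|_\infty$.
\end{Lemma}

\begin{proof}
We use induction on $\mu$. If $\mu=0$ then $X$ has $\Delta^{O(1)}$ points, and we take a line for each of them.

Let $\mu\ge1$. By (S3) and a coordinate projection, we may assume that $X$ is an open cell in $\RR^\mu$. We shall subdivide $X$ twice, using (S2)--(S4). Each time, the cells of lower dimension are handled by induction, so we may again assume that $X$ is a single open cell. Write its points as $(z,t)$ with $t\in\RR$, and put $\partial=\partial/\partial t$.

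First subdivide so that the $g_i$ are $C^1$, and each of the functions $\partial g_i$ and $|\partial g_i|-|\partial g_j|$ has constant sign (possibly zero). If every $\partial g_i$ vanishes, then $G$ depends only on $z$ and induction applies. Otherwise choose $i_0$ with $|\partial g_{i_0}|$ maximal. The map $(z,t)\mapsto(z,g_{i_0}(z,t))$ is a $C^1$ diffeomorphism onto an open set. After this change of variables,
$$X\subset\RR^{\mu-1}\times[-1,1]\qquad\text{and}\qquad\|\partial G\|_\infty\le1.$$

Now subdivide so that the $g_i$ are $C^{J+1}$ and each $\partial^jg_i$ with $j\le J+1$ has constant sign. We have $X=\{(z,t):z\in X',\ a(z)<t<b(z)\}$. With $\delta=\min\{t-a(z),b(z)-t\}$, we claim that
\begin{equation}\label{eq:cauchy}
\frac{|\partial^jg_i(z,t)|}{j!}\le\left(\frac6\delta\right)^j\qquad(0\le j\le J).
\end{equation}
Indeed, for $j\ge1$ the function $|\partial^jg_i(z,\cdot)|$ is monotone. So it is at least $|\partial^jg_i(z,t)|$ on one of the intervals $(t-\delta,t]$ and $[t,t+\delta)$. Take a $j$-th finite difference in that interval with step $h<\delta/j$. Its absolute value is at most $2^j$, and by the mean value theorem it is at least $h^j|\partial^jg_i(z,t)|$. Hence $|\partial^jg_i(z,t)|\le(2j/\delta)^j$, and \eqref{eq:cauchy} follows from $j^j\le e^jj!$.

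Write $t=a+\theta(b-a)$. We may move $\theta$ into $[2^{-J},1-2^{-J}]$, since this changes $G$ by at most $2^{1-J}$. Let $\Theta$ consist of the numbers $\frac12(\frac{12}{13})^l$ and $1-\frac12(\frac{12}{13})^l$ with $0\le l\le9J$. There is then $\theta_0\in\Theta$ such that
$$|t-t_0|\le\delta_0/13,\qquad\text{where }t_0=a+\theta_0(b-a),\quad\delta_0=\min\{t_0-a,b-t_0\}.$$
For each $\theta_0\in\Theta$, define functions on $X'$ by
$$G_j(z)=\frac{(\delta_0/6)^j}{j!}\,\partial^jG(z,t_0)\qquad(0\le j<J).$$
They take values in $[-1,1]^s$, and their coordinates have complexity $(s\Delta J)^{O(1)}$. Put $\tau=6(t-t_0)/\delta_0$, so that $|\tau|<1/2$. Between $t_0$ and $t$ the distance to the endpoints is at least $12\delta_0/13$. Taylor's theorem and \eqref{eq:cauchy} therefore give
$$\Big\|G(z,t)-\sum_{j<J}\tau^jG_j(z)\Big\|_\infty\le\left(\frac{6\cdot13}{12\delta_0}\cdot\frac{\delta_0}{13}\right)^J=2^{-J}.$$

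Apply the induction hypothesis to $(G_0,\dots,G_{J-1}):X'\to[-1,1]^{sJ}$. On each class, this map is within $O(2^{-J})$ of a subspace $U'\subset(\RR^s)^J$ of dimension at most $J^{\mu-1}$. Let $U$ be the sum of the $J$ projections of $U'$ to $\RR^s$. Then $\dim U\le J^\mu$. Since $\sum_j|\tau|^j\le2$, the point $G(z,t)$ is within $O(2^{-J})$ of $U$. It remains to classify each $(z,t)$ by $\theta_0$ and by the class of $z$.
\end{proof}

\section{Separating polynomials}

The points that we count may be extremely close to an algebraic hypersurface without lying on it. The following normalisation removes this difficulty. We include the short proof.

\begin{Lemma}[Barthe, Forster]\label{lem:forster}
Let $(\nu_b)_{b\in B}$ be a finite family of non-zero vectors in $\RR^s$, fewer than $|B|/s$ of which lie in any linear hyperplane. There is $T\in SL_s(\RR)$ such that the unit vectors $v_b=T\nu_b/|T\nu_b|$ satisfy
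\begin{equation}\label{eq:isotropic}
\frac1{|B|}\sum_{b\in B}\langle e,v_b\rangle^2=\frac1s\qquad\text{for every unit vector }e.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\beta|B|$ be the largest number of the $\nu_b$ in a hyperplane, so that $\beta<1/s$. By compactness there is $0<c\le\min_b|\nu_b|$ such that, for every unit vector $e$, we have $|\langle e,\nu_b\rangle|\ge c$ with at most $\beta|B|$ exceptions. If $T\in SL_s(\RR)$ has norm $\sigma$, it follows that $|T\nu_b|\ge c\sigma$ with at most $\beta|B|$ exceptions. Also $|T\nu_b|\ge c\sigma^{1-s}$ for all $b$. Thus
$$\frac1{|B|}\sum_b\log|T\nu_b|\ge\log c+(1-\beta s)\log\sigma,$$
and the left side attains a minimum at some $T$. Differentiating along $\exp(tS)T$ gives $\sum_b\langle Sv_b,v_b\rangle=0$ for every symmetric matrix $S$ of trace zero. Take $S=ee^{\mathsf T}-I/s$.
\end{proof}

\begin{Lemma}\label{lem:separate}
Let $\mu\ge1$, and let $X\subset\RR^{\mu+1}$ have complexity $\Delta$ and dimension at most $\mu$. Let $D,J,q$ be positive integers with
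$$s:=\binom{D+\mu+1}{\mu+1}\ge16qJ^\mu.$$
For every finite non-empty $B\subset X$, one of the following holds.
\begin{enumerate}
\item[(a)] A hypersurface of degree $D$ contains at least $|B|/s$ points of $B$.
\item[(b)] There are sets $B_1,\dots,B_q\subset B$, each of size at least $(\Delta D)^{-O(1)}|B|$, and polynomials $Q_1,\dots,Q_q$ of degree at most $D$, such that
$$Q_i(b)\ne0\quad\text{and}\quad|Q_j(b)|\le\eta|Q_i(b)|\qquad(b\in B_i,\ j\ne i),$$
where $\eta=O(s2^{-J})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that (a) fails. Let $\nu(x)\in\RR^s$ be the vector of all monomials of degree at most $D$. Apply Lemma \ref{lem:forster} to the vectors $\nu(b)$, and put $G(x)=T\nu(x)/|T\nu(x)|$. The graph of the $i$-th coordinate of $G$ is defined by
$$y^2|T\nu(x)|^2=(T\nu(x))_i^2,\qquad y\,(T\nu(x))_i\ge0.$$
Its restriction to $X$ therefore has complexity $(\Delta D)^{O(1)}$. Note that $J\le s\le(2D)^{O(1)}$. So Lemma \ref{lem:subspace} partitions $B$ into $R\le(\Delta D)^{O(1)}$ classes. Write $U(b)$ for the subspace attached to the class of $b$. The vector $v_b=G(b)$ is within Euclidean distance $O(\sqrt s\,2^{-J})$ of $U(b)$.

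Choose $b_1,\dots,b_{2q}\in B$ independently and uniformly at random, and put
$$W_i=\sum_{j\ne i}U(b_j),\qquad\text{so that }\dim W_i\le2qJ^\mu\le s/8.$$
Fix $i$, and condition on the $b_j$ with $j\ne i$. By \eqref{eq:isotropic}, the squared length of the projection of $v_b$ to $W_i$ has average at most $1/8$ over $b\in B$. It is therefore at most $1/2$ for at least three quarters of the points. Fix an orthonormal basis of $W_i^\perp$. For each of these points $b$, we can choose a basis vector $e$ with
\begin{equation}\label{eq:large}
|\langle e,v_b\rangle|\ge(2s)^{-1/2}.
\end{equation}
Sort these points into at most $Rs$ groups, according to their class and the chosen vector $e$. The groups of size less than $|B|/(4Rs)$ contain at most $|B|/4$ points in total. Call $i$ \emph{successful} if $b_i$ belongs to one of the other groups. This has probability at least $1/2$.

Hence some choice of $b_1,\dots,b_{2q}$ has at least $q$ successful indices, and we relabel so that $1,\dots,q$ are among them. For $i\le q$, let $B_i$ be the group containing $b_i$, let $e_i$ be its vector, and put $Q_i(x)=\langle e_i,T\nu(x)\rangle$.

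If $b\in B_i$ and $j\ne i$, then $U(b)=U(b_i)\subset W_j$ is orthogonal to $e_j$. So $|\langle e_j,v_b\rangle|=O(\sqrt s\,2^{-J})$. Comparing this with \eqref{eq:large} gives (b).
\end{proof}

\section{The progression case - the main lemma}

For a finite set $S\subset\ZZ^r$, let $h_E(S)$ be the dimension of the space of functions on $S$ given by real polynomials of degree at most $E$. Thus $1\le h_E(S)\le\binom{E+r}r$ when $S$ is non-empty. The next lemma is the only step in the proof of Theorem \ref{thm:prog} which depends on integrality in an essential way.

\begin{Lemma}\label{lem:rank}
Let $S_1,\dots,S_q$ be non-empty subsets of $S\subset[N]^r$. Let $Q_1,\dots,Q_q$ be real polynomials of degree at most $D$ in $r$ variables, with $Q_i\ne0$ and $|Q_j|\le\eta|Q_i|$ at every point of $S_i$, for all $j\ne i$. Put $n=\sum_ih_E(S_i)$. If $\eta<(nN^E)^{-2}$, then
$$h_{E+D}(S)\ge n/2.$$
\end{Lemma}

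\begin{proof}
For each $i$, choose $h_E(S_i)$ points of $S_i$, and equally many monomials of degree at most $E$, whose evaluation matrix $V_i$ is invertible. Let $V$ be the block diagonal $n\times n$ matrix with blocks $V_i$. Its entries are integers of absolute value at most $N^E$. So its singular values are at most $M:=nN^E$, and their product is $|\det V|\ge1$. It follows that at least $n/2$ of them are at least $1/M$.

Define a matrix $V'$ with the same rows and columns as follows. In the row of a chosen point $u\in S_i$ and the column of a monomial $\omega$ chosen for $S_j$, its entry is $Q_j(u)\omega(u)/Q_i(u)$. The diagonal blocks of $V'$ are the $V_i$, and its other entries have absolute value at most $\eta N^E$. Hence $V'-V$ has operator norm at most $\eta M<1/M$, and $V'$ has rank at least $n/2$.

After rescaling its rows, $V'$ is a matrix of values of the polynomials $Q_j\omega$ at points of $S$. These polynomials have degree at most $E+D$.
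\end{proof}

In the rest of this section and the next, implied constants are independent of $r$, $d$, $N$ and the polynomials $\pi_i$.

\begin{Lemma}\label{lem:main}
Let $\mu\ge1$, and let $X\subset\RR^{\mu+1}$ have complexity $\Delta$ and dimension at most $\mu$. Let $P\subset\RR^{\mu+1}$ be as in \eqref{eq:P}, and put $L=\Delta dr\log N$. Then $X\cap P$ is covered by $L^{O(r)}$ hypersurfaces of degree $L^{O(1)}$.
\end{Lemma}

\begin{proof}
Let $C_0$ be a sufficiently large constant, and put
$$\lambda=\lceil C_0L\rceil,\qquad q=2\lambda,\qquad D=\lambda^{\mu+2},\qquad J=\lambda D,\qquad\ell=(\mu+4)r.$$
The hypothesis of Lemma \ref{lem:separate} holds, because
$$s\ge\frac{D^{\mu+1}}{(\mu+1)!}=\frac{\lambda}{2(\mu+1)!}\,qJ^\mu.$$
Put $E_i=(\ell-i)dD$ for $0\le i\le\ell$. We have
\begin{equation}\label{eq:dimension}
\binom{E_0+r}r\le\big(e((\mu+4)dD+1)\big)^r\le(\lambda D)^r<\lambda^\ell.
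\end{equation}
Furthermore $\log(q\lambda^\ell N^{E_0})=O(LD)$, with a constant independent of $C_0$. The number $\eta$ in Lemma \ref{lem:separate} satisfies $\log(1/\eta)\ge\lambda D\log2-O(\log D)$. So, when $C_0$ is large,
\begin{equation}\label{eq:eta}
\eta<(q\lambda^\ell N^{E_0})^{-2}.
\end{equation}

We claim that every non-empty $B\subset X\cap P$ has at least $L^{-O(r)}|B|$ points on a hypersurface of degree $D$. Fix a preimage in $[N]^r$ of each point of $P$. For $B'\subset P$, write $h_E(B')$ for the value of $h_E$ on the set of these preimages.

Start with $B^{(0)}=B$. Given $B^{(i)}$ with $i<\ell$, apply Lemma \ref{lem:separate} to it. If (a) holds, stop. If (b) holds, consider the polynomials
$$\pi_0^D\,Q_j(\pi_1/\pi_0,\dots,\pi_{\mu+1}/\pi_0)\qquad(1\le j\le q).$$
They have degree at most $dD$, and on the preimages they satisfy the same inequalities as the $Q_j$. By \eqref{eq:dimension} and \eqref{eq:eta}, Lemma \ref{lem:rank} applies and gives
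$$\sum_{j=1}^qh_{E_{i+1}}(B_j)\le2h_{E_i}(B^{(i)}).$$
So we can take $B^{(i+1)}$ to be one of the sets $B_j$, with
$$h_{E_{i+1}}(B^{(i+1)})\le\lambda^{-1}h_{E_i}(B^{(i)})\qquad\text{and}\qquad|B^{(i+1)}|\ge L^{-O(1)}|B^{(i)}|.$$

If this process ran for $\ell$ steps, then \eqref{eq:dimension} would give $h_0(B^{(\ell)})<1$. This is impossible, as $B^{(\ell)}$ is non-empty. So (a) holds at some step $i<\ell$, which proves the claim.

Finally, apply the claim repeatedly to the set of points not yet covered. Since $\log|P|=O(L)$, nothing is left after $L^{O(r)}$ rounds.
\end{proof}

\section{The progression case - concluding the proof}

Theorem \ref{thm:sums} needs information about all of $Z\cap P$, and not only about the transcendental part. We therefore prove the following.

\begin{Theorem}\label{thm:cells}
Let $Z\subset\RR^m$ have complexity $\Delta$, let $P$ be as in \eqref{eq:P}, and put $L=\Delta dr\log N$. Then $Z\cap P$ is covered by $L^{O(r)}$ algebraic cells contained in $Z$.
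\end{Theorem}

\begin{proof}
We use induction on $\mu=\dim Z$. By (S3), we may assume that $Z$ is a cell. If $\mu=0$ or $\mu=m$, it is already algebraic.

Otherwise, for each choice of $\mu+1$ coordinates, apply Lemma \ref{lem:main} to the projections of $Z$ and $P$ to those coordinates. This covers $Z\cap P$ by $L^{O(r)}$ sets $Z\cap V$. Here $V$ is defined by $\binom m{\mu+1}$ non-trivial polynomial equations of degree $L^{O(1)}$, one in each set of $\mu+1$ coordinates.

Decompose each set $Z\cap V$ into $L^{O(1)}$ cells of complexity $L^{O(1)}$. Those of dimension $\mu$ are algebraic by definition. To the others we apply the induction hypothesis, in which $L$ is replaced by $L^{O(1)}$.
\end{proof}

Since $P$ is finite, Theorem \ref{thm:cells} also holds for a tame set $Z$, with $\Delta$ depending only on $Z$.

\begin{proof}[Proof of Theorem \ref{thm:prog}]
Apply Theorem \ref{thm:cells}. By Lemma \ref{lem:algcell}, the only cells which meet $Z^{\tr}$ are points.
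\end{proof}

\section{The small doubling case}

We use two structure theorems. The second is needed only for the second term in the definition of $\Phi$.

\begin{Theorem}[Gowers, Green, Manners and Tao \cite{GGMT}]\label{thm:PFR}
If $P\subset\ZZ^n$ is finite and $|P+P|\le K|P|$, then some $P'\subset P$ with $|P'|\ge K^{-O(1)}|P|$ has affine dimension $O(\log K)$. The constants are absolute.
\end{Theorem}

\begin{Theorem}[Raghavan \cite{Raghavan}]\label{thm:Raghavan}
Let $P\subset\RR^m$ be finite with $|P+P|\le K|P|$. There is $\kappa=O_\epsilon((\log K)^{1+\epsilon})$ such that $P$ is covered by $e^\kappa$ translates of a set $\phi(\ZZ^r\cap\mathcal B)$ of size at most $e^\kappa|P|$. Here $r\le\kappa$, the map $\phi$ is linear, and $\mathcal B\subset\RR^r$ is a symmetric convex body.
\end{Theorem}

Theorem \ref{thm:PFR} bounds the rank but not the side. A very crude bound for the side is enough for us, since Theorem \ref{thm:prog} involves only its logarithm.

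\begin{Lemma}\label{lem:lift}
Let $P\subset\RR^m$ satisfy $|P+P|\le K|P|$, and suppose that $P\subset\phi([M]^n)$ for some linear map $\phi$, where $n,M\ge1$. Then $P$ is covered by $K^{O(1)}$ progressions of rank $O(\log K)$ and side $N$, where $\log N=O(n\log(2nM))$.
\end{Lemma}

\begin{proof}
Choose a preimage $u_p\in[M]^n$ of each $p\in P$. Let $W\subset\RR^n$ be spanned by the vectors $u_a+u_b-u_c-u_d$ with $a+b=c+d$, and choose a basis of $W$ among these vectors. By Cramer's rule, $W$ is the kernel of an integer matrix $\psi$ whose entries have absolute value at most $(4nM)^n$. As $\phi$ vanishes on $W$, we have $\phi=\phi'\circ\psi$ for a linear map $\phi'$.

Put $\tilde P=\{\psi u_p:p\in P\}$. Then $\phi'$ maps $\tilde P$ bijectively to $P$, and $|\tilde P+\tilde P|=|P+P|$ by the definition of $W$. The coordinates of the points of $\tilde P$ are integers of absolute value at most $N_0=nM(4nM)^n$.

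Let $P'\subset\tilde P$ be given by Theorem \ref{thm:PFR}. By Ruzsa's covering lemma, $\tilde P$ is covered by $K^{O(1)}$ translates of $P'-P'$. This set lies in a subspace of dimension $r=O(\log K)$, on which some $r$ coordinates determine the others linearly. So $\phi'(P'-P')$ lies in a progression of rank $r$ and side $2N_0$.
\end{proof}

Recall that a set $S$ is \emph{dissociated} if its subset sums are distinct. If $S$ is a maximal dissociated subset of $P$, then every element of $P$ is a combination of elements of $S$ with coefficients in $\{0,\pm1\}$. Moreover,
\begin{equation}\label{eq:dissociated}
\binom{|S|}j\le|jP|\qquad(j\ge1).
\end{equation}

\begin{Theorem}\label{thm:maincells}
Under the hypotheses of Theorem \ref{thm:main}, the set $Z\cap P$ is covered by $\Phi(K,|P|)^{O(1)}$ algebraic cells contained in $Z$.
\end{Theorem}

\begin{proof}
We may assume that $K\le|P|$. Let $S$ be a maximal dissociated subset of $P$, and put $j=\lceil\log|P|\rceil$. Pl\"unnecke's inequality gives $|jP|\le K^j|P|\le(eK)^j$, so $|S|\le eKj$ by \eqref{eq:dissociated}. Apply Lemma \ref{lem:lift} with $n=|S|$ and $M=1$, and then apply Theorem \ref{thm:cells} to each progression. We have $L\le(K\log|P|)^{O(1)}$, and so the number of cells is at most $(K\log|P|)^{O(\log K)}$.

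For the other bound we use Theorem \ref{thm:Raghavan}. By the discrete John theorem \cite[Lemma 3.36]{TV}, there are $w_1,\dots,w_r\in\ZZ^r$ and positive integers $N_1,\dots,N_r$ with
$$\Big\{\sum_in_iw_i:|n_i|<N_i\Big\}\subset\ZZ^r\cap\mathcal B\subset\Big\{\sum_in_iw_i:|n_i|<r^{2r}N_i\Big\}.$$
If $\phi(w_i)\ne0$, the first inclusion gives $N_i\le e^\kappa|P|$. So $P$ is covered by $e^\kappa$ progressions of rank at most $\kappa$ and side $N$, where $\log N\le(\log|P|)^{O(1)}$. Theorem \ref{thm:cells} now gives $(\log|P|)^{O(\kappa)}$ cells.
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:maincells} and Lemma \ref{lem:algcell}.

\section{Weighted energy}

For $f:I\to\RR$, put
$$Z_f=\{x\in I^{2k}:f(x_1)+\dots+f(x_k)=f(x_{k+1})+\dots+f(x_{2k})\}.$$
If $f$ is tame then so is $Z_f$, by (S2).

\begin{Lemma}\label{lem:half}
Let $f$ be analytic, with $f'$ not algebraic. Then every algebraic cell contained in $Z_f$ has dimension at most $k$.
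\end{Lemma}

\begin{proof}
Let the cell have dimension $\mu\ge1$. Permute the coordinates and use Lemma \ref{lem:algcell}. On a small box $U\subset\RR^\mu$ we obtain an identity
$$\sum_{j\le\mu}\pm f(z_j)+\sum_{i>\mu}\pm f(g_i(z))=0,$$
in which the $g_i$ are Nash functions, that is, semialgebraic and analytic. Let $\mathcal K$ be the field of fractions of the ring of Nash functions on $U$. Differentiating in $z_j$ shows that $f'(z_j)$ lies in the $\mathcal K$-linear span of the $2k-\mu$ functions $f'(g_i(z))$.

On the other hand, $f'(z_1),\dots,f'(z_\mu)$ are linearly independent over $\mathcal K$. For suppose that $\sum_jc_j(z)f'(z_j)=0$, with Nash coefficients and, say, $c_1\ne0$. Fix $z_2,\dots,z_\mu$ so that $c_1$ does not vanish identically as a function of $z_1$. Then $f'$ is algebraic on an interval, and hence on $I$, which is a contradiction. Therefore $\mu\le2k-\mu$.
\end{proof}

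Following \cite{Chang,HRZ}, for non-negative weights $w=(w_a)_{a\in A}$ we put
$$E_{k,w}(f,A)=\sum_{(a_1,\dots,a_{2k})\in Z_f\cap A^{2k}}w_{a_1}\cdots w_{a_{2k}},\qquad\Lambda_k(f,A)=\max_{\sum w_a^2=1}E_{k,w}(f,A)^{1/k}.$$

\begin{Theorem}\label{thm:energy}
Under the hypotheses of Theorem \ref{thm:sums},
$$\Lambda_k(f,A)\le\Phi(K,|A|)^{O(1)}.$$
Moreover, $|kf(A')|\ge\Phi(K,|A|)^{-O(1)}|A'|^k$ for every $A'\subset A$.
\end{Theorem}

\begin{proof}
The set $A^{2k}\subset\RR^{2k}$ has doubling at most $K^{2k}$, and $\Phi(K^{2k},|A|^{2k})\le\Phi(K,|A|)^{O(1)}$. By Theorem \ref{thm:maincells}, $Z_f\cap A^{2k}$ is covered by $M=\Phi(K,|A|)^{O(1)}$ algebraic cells contained in $Z_f$. Lemma \ref{lem:half} and \eqref{eq:cellcount} give
\begin{equation}\label{eq:energy}
|Z_f\cap(A')^{2k}|\le M|A'|^k\qquad\text{for every }A'\subset A.
\end{equation}
The Cauchy--Schwarz inequality then gives $|kf(A')|\ge|A'|^k/M$. This proves the second assertion, and with it Theorem \ref{thm:sums}.

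For the first assertion, note that
$$E_{k,w}(f,A)=\lim_{T\to\infty}\frac1T\int_0^T\Big|\sum_{a\in A}w_ae^{itf(a)}\Big|^{2k}dt,$$
so that $E_{k,w}(f,A)^{1/2k}$ is subadditive in $w$. Suppose that $\sum w_a^2=1$. For $0\le j\le\log_2|A|$, the set where $2^{-j-1}<w_a\le2^{-j}$ has at most $4^{j+1}$ elements. By \eqref{eq:energy}, it contributes at most $2M^{1/2k}$. The remaining weights are at most $1/|A|$, and together they contribute at most $1$. Hence $\Lambda_k(f,A)=O(M^{1/k}(\log|A|)^2)$, which is of the required form.
\end{proof}

\section{Proof of Theorem \ref{thm:growth} and Corollary \ref{cor:subset}}

Let $Z$ be the graph of $f$. Since $f$ is analytic and not algebraic, $Z^{\tr}=Z$.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
We show that, if $c>0$ is small enough, every finite $B\subset Z$ with $|B|\ge2$ satisfies
\begin{equation}\label{eq:growth}
|kB|\ge|B|^{b},\qquad\text{where }b=\frac{c\log k}{\log\mathcal L},\quad\mathcal L=\log(k|B|).
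\end{equation}
The theorem follows on taking $B=\{(a,f(a)):a\in A\}$, because then $|kB|\le|kA|\,|kf(A)|$. The implied constants below do not depend on $c$.

Suppose that $|kB|<M:=|B|^b$. Since $|kB|\ge\max\{|B|,k\}$, we have
\begin{equation}\label{eq:range}
k>\mathcal L^{1/c}\qquad\text{and}\qquad|B|>\mathcal L^{1/c}.
\end{equation}
Put $j=\lfloor\log_2M\rfloor+1$. For small $c$ we have $j\le\mathcal L^3\le k$, and therefore $|jB|<M<2^j\le\binom{2j}j$. By \eqref{eq:dissociated}, a maximal dissociated subset of $B$ has size $n<2\mathcal L^3$.

Put $t=\lfloor\log_2k\rfloor$ and $K=\max\{2,M^{1/t}\}$. By the pigeonhole principle, there is $0\le i<t$ such that $P=2^iB$ satisfies $|P+P|\le K|P|$. By \eqref{eq:range},
$$\log K=O\left(\frac{c\log|B|}{\log\mathcal L}\right).$$
The set $P$ lies in a linear image of $[k]^n$, and it contains a translate of $B$. So Lemma \ref{lem:lift} covers $B$ by $K^{O(1)}$ progressions of rank $O(\log K)$ and side $N$, with $\log N\le\mathcal L^{O(1)}$. Theorem \ref{thm:prog} now gives
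$$|B|\le\mathcal L^{O(\log K)}\le|B|^{O(c)},$$
which is a contradiction when $c$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:subset}]
Let $M$ be the product of the sizes of the two sets of subset sums, and put $k=\lfloor\sqrt n\rfloor$. Choose disjoint sets $B_1,\dots,B_k\subset\{(a,f(a)):a\in A\}$, each of size $k$. Put $X_0=\{0\}$ and $X_i=B_1+\dots+B_i$, so that $|X_i|\le M$ for all $i$.

For some $i$ we have $|X_{i-1}+B_i|\le M^{1/k}|X_{i-1}|$. Pl\"unnecke's inequality then gives $|kB_i|\le M|X_{i-1}|\le M^2$. By \eqref{eq:growth},
$$M^2\ge\exp\left(\frac{c(\log k)^2}{\log\log(k^2)}\right),$$
and the corollary follows.
\end{proof}

\end{document}
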